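\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand\BC{\mathbf C}
\newcommand\BR{\mathbf R}
\newcommand\BZ{\mathbf Z}
\newcommand\BH{\mathbf H}
\newcommand\BK{\mathbf K}
\newcommand\HH{\mathbb H}
\newcommand\CB{\mathcal B}
\newcommand\CD{\mathcal D}
\newcommand\CI{\mathcal I}
\newcommand\CJ{\mathcal J}
\newcommand\CK{\mathcal K}
\newcommand\CQ{\mathcal Q}
\newcommand\CZ{\mathcal Z}
\newcommand\ol{\overline}
\newcommand\wh{\widehat}
\newcommand\iv{^{-1}}
\newcommand\e{\epsilon}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}
\newcommand\sgn{\operatorname{sgn}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\para#1{\par\medskip\textbf{#1}\addtocounter{thm}{1}}
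\def\rem#1{\par\medskip\noindent\textbf{Remark #1}\addtocounter{thm}{1}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\begin{center}
{\bf Springer correspondence for finite Coxeter groups}
\\
{\bf -- Tempered modules and Green functions without algebraic groups --}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{quote}
\small
{\sc Abstract.}
Let $W$ be a finite Coxeter group, crystallographic or not, and let $\HH$ be a graded
Hecke algebra of $W$ with arbitrary positive parameters. We construct a canonical
unitriangular bijection (Springer correspondence) between the irreducible representations
of $W$ and the irreducible tempered $\HH$-modules with real central character.
These modules carry gradings whose characters solve the Lusztig--Shoji algorithm, so
the resulting Green functions are polynomials with nonnegative integer coefficients.
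The correspondence extends to all irreducible $\HH$-modules. The proof uses neither
algebraic groups nor the classification of Coxeter groups. It applies in particular to
$H_3$, to $H_4$, and to $F_4$ with unequal parameters.
\end{quote}

\bigskip
\begin{center}
{\sc Introduction}
\end{center}

Let $W$ be the Weyl group of a complex reductive group $G$. For a nilpotent element $e$
of the Lie algebra of $G$, let $\CB_e$ be the Springer fibre. For an irreducible
representation $\rho$ of the component group of the centralizer of $e$, let
$H^{\bullet}(\CB_e)_{\rho}$ be the multiplicity space of $\rho$.
By [Sp] and [BM], the conjugacy classes of pairs $(e,\rho)$ for which this space is
nonzero are in bijection with $\Irr W$, say by $(e,\rho)\mapsto\chi_{e,\rho}$, and
\begin{equation*}
\tag{1}
H^{\bullet}(\CB_e)_{\rho}\simeq \chi_{e,\rho}\oplus
   \bigoplus_{(e',\rho')}\chi_{e',\rho'}^{\oplus m(e',\rho')},
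\end{equation*}
where $e'$ runs over orbits strictly larger than that of $e$. The graded multiplicities
in (1) give the Green functions, and the Lusztig--Shoji algorithm computes them.

A long-standing question asks how much of this exists for a reflection group which is
not a Weyl group (see [A], [GM], [Sh1]). Shoji [Sh2] obtained a correspondence for
$G(r,1,n)$ from the exotic symmetric space of level $r$, extending the case $r=2$ due to
Kato [K1]. His construction still rests on the flag variety of a classical group, and so
it cannot reach a group such as $H_4$.

In this paper we treat all real reflection groups. Let $V$ be a Euclidean space,
$W\subset O(V)$ a finite reflection group, and $\HH$ a graded Hecke algebra of $W$ with
positive parameters (see 3.1). For a Weyl group with equal parameters, the spaces in (1),
tensored with the sign character, are the restrictions to $W$ of the irreducible tempered
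$\HH$-modules with real central character, and the central character determines the
orbit of $e$ ([KL], [L3]). For general $W$, these modules are therefore the natural
substitutes for the cohomology of Springer fibres, and their central characters are the
substitutes for nilpotent orbits ([HO], [KR]).

We prove that there is a unique bijection $\chi\mapsto\pi_{\chi}$ from $\Irr W$ onto the
set of irreducible tempered $\HH$-modules with real central character such that $\chi$
occurs in $\pi_{\chi}$. If $\nu_{\chi}\in V$ denotes the dominant central character of
$\pi_{\chi}$, then
\begin{equation*}
\tag{2}
\pi_{\chi}|_W\simeq\chi\oplus\bigoplus_{|\nu_{\psi}|>|\nu_{\chi}|}\psi^{\oplus m_{\chi\psi}}
\end{equation*}
(Theorem 4.4). For example, there are exactly 34 such modules in type $H_4$, and their
restrictions form a $\BZ$-basis of the representation ring of $W$.

The subspace $\chi$ generates a filtration of $\pi_{\chi}$. Let $K_{\chi\psi}(q)$ be the
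graded multiplicity of $\psi$ in the associated graded module $K_{\chi}$, and let
$\Omega$ be the matrix of fake degrees of the tensor products $\chi\otimes\psi$. We show that
\begin{equation*}
\tag{3}
\Omega={}^tK\,\Lambda\,K,
\end{equation*}
where $\Lambda$ has entries in $\BZ[q]$ and is block diagonal for the partition of
$\Irr W$ by $\nu_{\chi}$ (Theorem 5.5). Thus the Lusztig--Shoji algorithm for this
partition has a solution in polynomials, with $K$ nonnegative. The modules $K_{\chi}$ form
a Kostka system in the sense of Kato [K2], and they satisfy his Ext-orthogonality
(Theorem 5.3).

We obtain (2) as the case $\xi=0$ of a canonical bijection
\begin{equation*}
\tag{4}
\Irr\HH\simeq\Irr(\BC[V]\rtimes W)
   =\{(\xi,\sigma)\mid\xi\in V_{\BC},\ \sigma\in\Irr W_{\xi}\}/W,
\end{equation*}
which preserves lowest $W$-types with their multiplicities, and under which tempered
modules correspond to purely imaginary $\xi$ (Theorem 4.3). This is an analogue of the
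Mackey--Higson bijection for real groups [Af], and it has the form predicted in [ABPS].

The proof keeps one feature of [Sh2]: the Springer resolution is studied together with a
whole family of smaller vector bundles over the flag variety. We replace these bundles by
the regions of the arrangement of hyperplanes $\alpha=0$, $\alpha=k_{\alpha}$ in $V$, which
exist for every $W$. The regions are the objects of an algebra $\CZ$ of divided difference
operators. This algebra is Morita equivalent to the Rees algebra of $\HH$, whose
parameter we denote by $\hbar$. We filter $\CZ$ by the distance of a region from the
origin. Strict convexity of the Euclidean ball shows that each layer is governed by an
algebra attached to a single point $\nu\in V$, and translation by $\hbar\nu$ shows that
this algebra does not depend on $\hbar$. Comparing $\hbar=0$ with $\hbar=1$ gives the
correspondence.

Several ingredients come from earlier work. The description of Hecke algebras by
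vanishing conditions is due to Ginzburg, Kapranov and Vasserot [GKV]. Algebras whose
objects are regions, with bases given by galleries, appear in work of Sauter [Sa],
Webster [W2] and Liu [Li]. The algebras $\CQ_{\nu}$ of 2.1 are modelled on Webster's
steadied quotients [W1]. The use of the nearest point goes back to Langlands, Kempf [Ke]
and Kirwan [Ki], and the non-zero-divisor argument in Theorem 2.5 imitates that of Atiyah
and Bott [AB].

For Weyl groups with parameters of geometric origin, (2) and (3) are known by geometry
([KL], [L2], [L3], [K2]), and our proof is a new one. Type $B_n$ with general parameters
is treated in [CK] and [K2]. Solleveld [So] proves a triangularity statement like (2) for
crystallographic root systems, type by type and with restrictions on the parameters in
type $F_4$; an exotic correspondence for $F_4$ is given by Antor [An]. In the
noncrystallographic case, tempered modules were computed for dihedral groups in [KR] and
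for $H_3$ in [Kr], and Green functions for dihedral groups were studied in [AA]. To our
knowledge, (2) and (4) are new for $H_4$, (3) is new for $H_3$ and $H_4$, and no uniform
proof of (2) was known. Our method needs real chambers, and it does not cover
non-real complex reflection groups.

\bigskip
\begin{center}
{\bf Contents}
\end{center}
\medskip

1. \ The algebra of regions

2. \ Stratification by the distance from the origin

3. \ Graded Hecke algebras

4. \ Springer correspondence

5. \ Green functions

\bigskip
\section{The algebra of regions}

\para{1.1.}
Let $V$ be a Euclidean space and $W\subset O(V)$ a finite group generated by reflections.
We fix a $W$-stable set $\Phi\subset V^*$ of roots, consisting of two opposite linear
forms $\pm\alpha$ for each reflection $s_{\alpha}\in W$. The lengths of the roots are
otherwise arbitrary. Let $C$ be an open Weyl chamber, $\Phi^{\pm}$ the corresponding sets of
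positive and negative roots, and $\ell$ the length function. Points of $\ol C$ are called
dominant.

Put $S=\BC[V_{\BC}]$ and $R=S[\hbar]$, graded so that $V^*$ and $\hbar$ have degree 1.
Put $R'=R[\Phi\iv]$ and $\partial_{\alpha}=\alpha\iv(1-s_{\alpha})\in R'\rtimes W$.
The nil Hecke algebra $\CD$ is the subalgebra of $R'\rtimes W$ generated by $R$ and the
$\partial_{\alpha}$. It contains $W$. It is a free left $R$-module on elements
$\partial_w$ $(w\in W)$, where $\partial_w$ is the sum of
$\pm(\prod_{\alpha\in\Phi^+\cap w\Phi^-}\alpha\iv)\,w$ and an $R'$-linear combination of
shorter elements of $W$ ([KK], [Hi, Ch.~IV]). This has the following consequence.

\medskip\noindent
(1.1.1) \ If $\sum_uf_uu\in\CD$ and $f_u=0$ whenever $\ell(u)>\ell(w)$, then
$f_w\in R\cdot\prod_{\alpha\in\Phi^+\cap w\Phi^-}\alpha\iv$.

\para{1.2.}
Let $N\subset V^*\setminus\{0\}$ be a finite $W$-stable set. We call the affine
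hyperplanes $\beta=1$ $(\beta\in N)$ \emph{walls}, and the hyperplanes $\alpha=0$
$(\alpha\in\Phi)$ \emph{mirrors}. A \emph{region} is a connected component of the
complement of all walls and mirrors in $V$. For a region $X$, put
\begin{equation*}
U(X)=\{\beta\in N\mid\beta>1\text{ on }X\}.
\end{equation*}
Then $U(wX)=wU(X)$. For $\beta\in N$ put $\wh\beta=\beta-\hbar$. These are pairwise
non-associate primes of $R$, and they remain so in $R'$. For regions $X,Y$ we define
\begin{equation*}
\CZ(Y,X)=\Bigl\{\sum_wf_ww\in\CD\Bigm|
   \wh\beta\text{ divides }f_w\text{ in }R'\text{ for all }
   \beta\in U(wX)\setminus U(Y)\Bigr\}.
\end{equation*}
We have $\CZ(Y',Y)\CZ(Y,X)\subset\CZ(Y',X)$. Indeed, consider a term $f_w\,w(f'_u)\,wu$ of
a product, and take $\beta\in U(wuX)\setminus U(Y')$. If $\beta\in U(wY)$, then $\wh\beta$
divides $f_w$. Otherwise $w\iv\beta\in U(uX)\setminus U(Y)$, and $\wh\beta$ divides $w(f'_u)$.

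Hence
\begin{equation*}
\CZ=\CZ(W,N)=\bigoplus_{X,Y}\CZ(Y,X)
\end{equation*}
is a graded algebra under matrix multiplication. Let $e_X$ be the identity element of
$\CZ(X,X)$, so that $\CZ(Y,X)=e_Y\CZ e_X$. Each $\CZ(X,X)$ contains $R$, and $R^W$ is
central in $\CZ$. The elements $w\in\CZ(wX,X)$ and $w\iv\in\CZ(X,wX)$ are inverse to each
other. In particular $e_X$ and $e_{wX}$ generate the same two-sided ideal.

\rem{1.3.}
The following comparison is only motivation, and is not used below. Suppose that $W$ is
the Weyl group of $G$, and that $N$ consists of positive multiples of the nonzero weights
of a $G$-module. A region $X\subset C$ then stands for the bundle $G\times^BU$, where $U$
has weights $U(X)$. The space $\CZ(Y,X)$ imitates the equivariant Borel--Moore homology
of the fibre product of two such bundles. For type $C_n$, take for $N$ the forms
$\pm x_i\pm x_j$ together with $r-1$ suitably rescaled copies of $\{\pm x_i\}$. Then the
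varieties $\widetilde{\mathcal X}_{\mathbf m,\mathrm{uni}}$ of exotic type in [Sh2] all
correspond to regions. Sections 1 and 2 apply to every $N$, and from Section 3 on we
take $N=\Phi$.

\para{1.4.}
A \emph{gallery} $\gamma$ from $X$ to $Y$ is a sequence of regions $X=X_0,\dots,X_m=Y$ in
which consecutive terms are separated by exactly one wall or mirror. It is \emph{minimal}
if no hyperplane is crossed twice. A generic line segment gives a minimal gallery between
any two regions. We attach to the $i$-th step an element $\phi_i\in\CZ(X_i,X_{i-1})$
as follows.

If the step crosses the wall $\beta=1$, put $\phi_i=\wh\beta$ when $\beta\in U(X_{i-1})$,
and $\phi_i=1$ otherwise. If it crosses the mirror $\alpha=0$, where $\alpha>0$ on $X_i$,
put $\phi_i=\partial_{\alpha}$. This lies in $\CZ(X_i,X_{i-1})$, because
$X_i=s_{\alpha}X_{i-1}$ and $U(X_i)=U(X_{i-1})$.

Put $\phi_{\gamma}=\phi_m\cdots\phi_1\in\CZ(Y,X)$. Then
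$\phi_{w\gamma}=w\phi_{\gamma}w\iv$. Let $d(Y,X)$ be the number of mirrors which separate
$X$ and $Y$, and put
\begin{equation*}
c(Y,X)=\prod_{\beta\in U(X)\setminus U(Y)}\wh\beta\ \Big/
       \prod_{\substack{\alpha\in\Phi\\ \alpha|_Y>0>\alpha|_X}}\alpha .
\end{equation*}
If $\gamma$ is minimal, then
\begin{equation*}
\tag{1.4.1}
\phi_{\gamma}\in c(Y,X)+\sum_{u\,:\,d(Y,uX)<d(Y,X)}R'u.
\end{equation*}
To see this, expand the product. Taking the term $\alpha\iv$ from every
$\partial_{\alpha}$ gives $c(Y,X)$. Any other term is a multiple of the ordered product $u$
of the reflections in $p\ge1$ of the mirrors crossed. The Weyl chambers containing the
$X_i$ form a gallery of length $d(Y,X)$. Folding it along these $p$ mirrors shows that
$d(Y,uX)\le d(Y,X)-p$.

\begin{prop}
For each $w\in W$, let $h_w\in\CZ(Y,X)$ be an element of
\begin{equation*}
\pm c(Y,wX)\,w+\sum_{u\,:\,d(Y,uX)<d(Y,wX)}R'u.
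\end{equation*}
Then $(h_w)_{w\in W}$ is a basis of $\CZ(Y,X)$, both as a left and as a right $R$-module.
One may take $h_w=\phi_{\gamma_w}w$, where $\gamma_w$ is any minimal gallery from $wX$ to $Y$.
\end{prop}

\begin{proof}
The last assertion follows from (1.4.1), and linear independence follows from
triangularity. Let $h=\sum f_uu\in\CZ(Y,X)$ be nonzero, and choose $w$ with $f_w\ne0$ and
$d(Y,wX)$ maximal. Take $x,y\in W$ with $X\subset xC$ and $Y\subset yC$. Then
$d(Y,uX)=\ell(y\iv ux)$ for all $u$. By (1.1.1) applied to $y\iv hx$, the denominator of
$f_w$ divides that of $c(Y,wX)$. By the definition of $\CZ(Y,X)$, the numerator of $c(Y,wX)$
divides $f_w$. Hence $f_w\in R\,c(Y,wX)$. We can therefore remove the term $f_ww$ by
subtracting a left, or a right, $R$-multiple of $h_w$. Induction finishes the proof.
\end{proof}

\para{1.6.}
By Proposition 1.5, $\CZ$ is a free $R^W$-module of finite rank. So a simple $\CZ$-module
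is finite dimensional, and $R^W$ acts on it by evaluation at a point $(\lambda,\kappa)$,
with $\lambda\in V_{\BC}$ determined up to $W$ and $\kappa\in\BC$. We call $W\lambda$, or
$\lambda$, its central character.

Let $M$ be a finite dimensional $\CZ$-module on which $\hbar$ acts by a scalar $\kappa$.
For $\mu\in V_{\BC}$, let $M(X,\mu)$ be the generalized $\mu$-weight space of $S$ on $e_XM$.

\begin{lem}
\begin{enumerate}
\item $M(X,\mu)\simeq M(wX,w\mu)$ for all $w\in W$.
\item If $\beta(\mu)\ne\kappa$ for every wall $\beta=1$ which separates $X$ and $Y$, then
$M(X,\mu)\simeq M(Y,\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply $w\in\CZ(wX,X)$. For (ii), consider
$g_{YX}=\prod_{\beta\in U(X)\setminus U(Y)}\wh\beta\in\CZ(Y,X)$, which commutes with $S$.
Both $g_{XY}g_{YX}$ and $g_{YX}g_{XY}$ equal the product of the $\wh\beta$ over the
separating walls. This product is invertible on the $\mu$-weight spaces.
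\end{proof}

\section{Stratification by the distance from the origin}

\para{2.1.}
For a region $X$, let $\|X\|$ be the distance from $0$ to $\ol X$. It is attained at a
unique point, and $\|wX\|=\|X\|$.

Fix $\nu\in V$. Its stabilizer $W_{\nu}$ is a reflection group, with roots
$\Phi_{\nu}=\{\alpha\in\Phi\mid\alpha(\nu)=0\}$. Put $N_{\nu}=\{\beta\in N\mid\beta(\nu)=1\}$ and
$\CZ_{\nu}=\CZ(W_{\nu},N_{\nu})$. The walls and mirrors of $(W_{\nu},N_{\nu})$ are those of
$(W,N)$ which contain $\nu$, so its regions are open cones with vertex $\nu$. We say that
a region $X$ of $(W,N)$ is \emph{adjacent} to $\nu$ if $\nu\in\ol X$. Each cone contains
exactly one region adjacent to $\nu$, and we identify the two. For such regions
$\CZ_{\nu}(Y,X)\subset\CZ(Y,X)$. Hence $\CZ_{\nu}$ is a subalgebra of $e_{\nu}\CZ e_{\nu}$,
where $e_{\nu}$ is the sum of the $e_X$ over the regions adjacent to $\nu$.

For any region $X$, let $X^{\nu}$ be the region adjacent to $\nu$ which lies in the same
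cone as $X$. The following observation is the only use of convexity.

\medskip\noindent
(2.1.1) \ If $\ol X$ contains a point $x\ne\nu$ with $|x|\le|\nu|$, then $\|X^{\nu}\|<|\nu|$.

\medskip
Indeed, for small $\varepsilon>0$ the point $\nu+\varepsilon(x-\nu)$ lies in the closure of
$X^{\nu}$, and its norm is less than $|\nu|$.

Let $\CI_{\nu}$ be the two-sided ideal of $\CZ_{\nu}$ generated by the $e_X$ with $X$
adjacent to $\nu$ and $\|X\|<|\nu|$. Put
\begin{equation*}
\CQ_{\nu}=\CZ_{\nu}/\CI_{\nu}.
\end{equation*}
If $\CQ_{\nu}\ne0$, then $\nu$ is the point nearest to $0$ in the closure of some region.
So this happens for only finitely many $\nu$.

Let $S_{\nu}\subset R$ be the algebra generated by the forms $f-\hbar f(\nu)$ with
$f\in V^*$. It is graded and $W_{\nu}$-stable, it is isomorphic to $S$, and
$R=S_{\nu}[\hbar]$. It contains $\Phi_{\nu}$ and every $\wh\beta$ with $\beta\in N_{\nu}$.
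Let $Z_{\nu}\subset\CZ_{\nu}$ be the subalgebra of elements with coefficients in
$S_{\nu}[\Phi_{\nu}\iv]$. It contains the gallery bases of Proposition 1.5, and hence
$\CZ_{\nu}=Z_{\nu}\otimes\BC[\hbar]$. Since $\CI_{\nu}$ is generated by elements of
$Z_{\nu}$, we obtain
\begin{equation*}
\tag{2.1.2}
\CQ_{\nu}=Q_{\nu}\otimes\BC[\hbar],
\end{equation*}
where $Q_{\nu}$ is the image of $Z_{\nu}$. It is a graded algebra, finite over the central
subalgebra coming from $S_{\nu}^{W_{\nu}}\simeq S^{W_{\nu}}$.

\begin{lem}
Let $X$ be a region. Let $w$ run over a set of representatives of $W_{\nu}\backslash W$
containing $1$, and put $X_w=(wX)^{\nu}$. There exist homogeneous elements
$a_w\in\CZ(X_w,X)$ and $b_w\in\CZ(X,X_w)$ such that the maps
\begin{align*}
\bigoplus_w\CZ_{\nu}e_{X_w}&\to e_{\nu}\CZ e_X,&(h_w)&\mapsto\sum_wh_wa_w,\\
\bigoplus_we_{X_w}\CZ_{\nu}&\to e_X\CZ e_{\nu},&(h_w)&\mapsto\sum_wb_wh_w
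\end{align*}
are bijective. If $X$ is adjacent to $\nu$, then $a_1=b_1=e_X$.
\end{lem}

\begin{proof}
Let $\gamma_w$ be a minimal gallery from $wX$ to $X_w$, and put $a_w=\phi_{\gamma_w}w$.
Let $Y$ be adjacent to $\nu$. For $u\in W_{\nu}$, let $\delta$ be a minimal gallery from
$uX_w$ to $Y$. The gallery $u\gamma_w$ crosses only hyperplanes which do not contain $\nu$,
and $\delta$ crosses only hyperplanes which contain $\nu$. So their concatenation is a
minimal gallery from $uwX$ to $Y$. The corresponding basis element of $\CZ(Y,X)$ in
Proposition 1.5 is $(\phi_{\delta}u)a_w$. For fixed $w$, the elements $\phi_{\delta}u$
$(u\in W_{\nu})$ form a left $R$-basis of $\CZ_{\nu}(Y,X_w)$, by the same proposition for
$(W_{\nu},N_{\nu})$. This proves the first assertion. For the second, reverse all the
galleries, put $b_w=w\iv\phi_{\gamma_w^{\mathrm{rev}}}$, and use the right $R$-bases.
\end{proof}

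\begin{lem}
\begin{enumerate}
\item Let $M$ be a simple $\CZ$-module with $\hbar=1$ and central character $\lambda$, where
$\re\lambda=\nu$. Then $M(Y,\lambda)\ne0$ for some $Y$ adjacent to $\nu$.
\item The ideal $\CZ e_{\nu}\CZ$ contains a homogeneous element $z_{\nu}\in R^W$ which is not
a zero divisor on $\CQ_{\nu}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma 1.7 (i), $M(X,\lambda)\ne0$ for some $X$. A wall $\beta=1$ which separates $X$ and
$X^{\nu}$ does not contain $\nu$, so $\beta(\lambda)\ne1$. Lemma 1.7 (ii) now gives (i), with
$Y=X^{\nu}$.

By (i), the algebra $\CZ/\CZ e_{\nu}\CZ$ has no simple module over the point $(\nu,1)$.
By Nakayama's lemma, its annihilator in $R^W$ contains an element which is nonzero at this
point. The annihilator is a homogeneous ideal, so it contains a homogeneous $z_{\nu}$, of
degree $d$ say, with $z_{\nu}(\nu,1)=1$. In $S_{\nu}^{W_{\nu}}[\hbar]$ this element is a monic
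polynomial of degree $d$ in $\hbar$. By (2.1.2) it is not a zero divisor on $\CQ_{\nu}$.
\end{proof}

\para{2.4.}
For $t\ge0$, let $\CJ_t$ (resp. $\CJ_t^+$) be the two-sided ideal of $\CZ$ generated by the
$e_X$ with $\|X\|<t$ (resp. $\|X\|\le t$). As $t$ varies, these ideals form a finite chain
from $0$ to $\CZ$. Every region with $\|X\|=t$ is $W$-conjugate to one adjacent to a dominant
point of norm $t$. Hence $\CJ_t^+$ is generated by $\CJ_t$ and the $e_{\nu}$ with
$\nu\in\ol C$, $|\nu|=t$. The next theorem is the main step of the paper.

\begin{thm}
Fix $t\ge0$ and put $\ol\CZ=\CZ/\CJ_t$. Let $\nu,\nu'$ denote dominant points of norm $t$.
\begin{enumerate}
\item The inclusion of $\CZ_{\nu}$ induces an isomorphism
$\CQ_{\nu}\simeq e_{\nu}\ol\CZ e_{\nu}$. If $\nu\ne\nu'$, then $e_{\nu}\ol\CZ e_{\nu'}=0$.
\item The left $\CQ_{\nu}$-module $e_{\nu}\ol\CZ$ and the right $\CQ_{\nu}$-module
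$\ol\CZ e_{\nu}$ are finitely generated and projective.
\item Multiplication gives an isomorphism
\begin{equation*}
\bigoplus_{\nu}\ol\CZ e_{\nu}\otimes_{\CQ_{\nu}}e_{\nu}\ol\CZ\ \simeq\ \CJ_t^+/\CJ_t.
\end{equation*}
\item $\CJ_t^+/\CJ_t$ and $\ol\CZ$ are torsion free over $\BC[\hbar]$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Y$ be a region with $\|Y\|<t$. By (2.1.1), we have $e_{(wY)^{\nu}}\in\CI_{\nu}$ for every
$w\in W$. Hence $e_{\nu}\CZ e_Y\subset\CI_{\nu}\CZ$ by Lemma 2.2. Since
$\CI_{\nu}\subset\CJ_t$, it follows that
\begin{equation*}
e_{\nu}\CJ_t=\CI_{\nu}\CZ .
\end{equation*}
In the same way $\CJ_te_{\nu}=\CZ\CI_{\nu}$. So Lemma 2.2 gives, for every region $X$,
\begin{equation*}
\tag{2.5.1}
e_{\nu}\ol\CZ e_X\simeq\bigoplus_w\CQ_{\nu}e_{X_w},\qquad
e_X\ol\CZ e_{\nu}\simeq\bigoplus_we_{X_w}\CQ_{\nu}.
\end{equation*}
This proves (ii).

Suppose that $X$ is adjacent to $\nu'$. Then $w\nu'$ lies in the closure of $wX$. By
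(2.1.1), the $w$-th term in (2.5.1) vanishes unless $w\nu'=\nu$. As both points are dominant,
this equality forces $\nu'=\nu$ and $w\in W_{\nu}$, so that $w=1$. This proves (i).

Put $D_{\nu}=\ol\CZ e_{\nu}\otimes_{\CQ_{\nu}}e_{\nu}\ol\CZ$. The map in (iii) is surjective
by 2.4. Let $\CK$ be its kernel. By (i), we have $e_{\nu}D_{\nu'}=0$ for $\nu'\ne\nu$, and
$e_{\nu}D_{\nu}=e_{\nu}\ol\CZ$ maps injectively to $\ol\CZ$. Hence $e_{\nu}\CK=0$. Since $\CK$ is
a left $\CZ$-module, it is killed by $\CZ e_{\nu}\CZ$, and so by the element $z_{\nu}$ of
Lemma 2.3. On the other hand, (2.5.1) shows that $D_{\nu}$, as an $R^W$-module, is a direct
sum of modules of the form $e_Y\CQ_{\nu}e_X$. Thus $z_{\nu}$ is injective on $D_{\nu}$, and the
projection of $\CK$ to $D_{\nu}$ is zero. As this holds for every $\nu$, (iii) follows.

The same description of $D_{\nu}$, together with (2.1.2), shows that $\CJ_t^+/\CJ_t$ is torsion
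free. The algebra $\ol\CZ$ has a finite filtration by such quotients, which gives (iv).
\end{proof}

\para{2.6.}
For a simple $\CZ$-module $M$, put
\begin{equation*}
\|M\|=\min\{\|X\|\mid e_XM\ne0\}.
\end{equation*}
If $t=\|M\|$, then $M$ is a $\CZ/\CJ_t$-module, and $e_{\nu}M\ne0$ for some dominant $\nu$
of norm $t$. Then $e_{\nu}M$ generates $M$, so this $\nu$ is unique by Theorem 2.5 (i). By
(2.1.2), $e_{\nu}M$ is a simple $Q_{\nu}$-module. We call $(\nu,e_{\nu}M)$ the \emph{label} of
$M$.

A simple $Q_{\nu}$-module $E$ has a central character $\xi(E)\in V_{\BC}/W_{\nu}$, given by the
action of $S_{\nu}^{W_{\nu}}\simeq S^{W_{\nu}}$.

\begin{cor}
For each $\kappa\in\BC$, taking labels gives a bijection from the set of simple
$\CZ$-modules with $\hbar=\kappa$ onto $\coprod_{\nu\in\ol C}\Irr Q_{\nu}$. The module with
label $(\nu,E)$ has central character $\kappa\nu+\xi(E)$.
\end{cor}

\begin{proof}
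For an idempotent $e$ of any algebra $B$, the functor $M\mapsto eM$ gives a bijection from
the simple $B$-modules not killed by $e$ onto the simple $eBe$-modules. Apply this to
$e_{\nu}\in\CZ/\CJ_{|\nu|}$, and use Theorem 2.5 (i) and (2.1.2). The central character is
read off from the definition of $S_{\nu}$.
\end{proof}

\section{Graded Hecke algebras}

\para{3.1.}
Let $\BH$ be the graded $\BC[\hbar]$-algebra generated by $R$ and a copy
$\{T_w\mid w\in W\}$ of $W$, with the relations
\begin{equation*}
T_sf-s(f)T_s=\hbar\,\frac{f-s(f)}{\alpha}\qquad(f\in R)
\end{equation*}
for each simple reflection $s=s_{\alpha}$, $\alpha\in\Phi^+$. Multiplication gives a bijection
$R\otimes\BC W\to\BH$ ([L1]; see [HO], [KR] for noncrystallographic $W$). We put
\begin{equation*}
\HH=\BH/(\hbar-1),\qquad A=\BH/(\hbar)=S\rtimes W.
\end{equation*}
The usual parameter $k_{\alpha}>0$ on the right hand side of the relation is absorbed by
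replacing $\alpha$ with $\alpha/k_{\alpha}$. Since the root lengths in 1.1 are arbitrary,
$\HH$ is a general graded Hecke algebra with positive parameters. Nonzero real parameters
reduce to this case by changing the signs of some of the $T_s$.

A finite dimensional $\HH$-module is \emph{tempered} if every weight $\mu$ of $S$ on it
satisfies $(\re\mu,x)\le0$ for all $x\in C$. With this standard convention the Steinberg
module is tempered, and its restriction to $W$ is $\sgn$.

From now on we take $N=\Phi$ and $\CZ=\CZ(W,\Phi)$. Let $O$ be the region on which
$\alpha<-1$ for all $\alpha\in\Phi^+$. Then $U(O)=\Phi^-$.

\begin{lem}
The assignment $T_s\mapsto s+\hbar\partial_{\alpha}$ gives an isomorphism
$\BH\simeq e_O\CZ e_O$.
\end{lem}

\begin{proof}
This formula describes the action of $T_s$ on the induced module
$\BH\otimes_{\BC W}\BC=R$. So it defines a homomorphism $\BH\to\CD$. We have
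\begin{equation*}
s+\hbar\partial_{\alpha}=\frac{\hbar}{\alpha}+\frac{\wh\alpha}{\alpha}\,s,
\qquad U(sO)\setminus U(O)=\{\alpha\},
\end{equation*}
and hence the image lies in $\CZ(O,O)$. A reduced expression of $w$ shows that the image of
$T_w$ is the sum of $(\prod_{\alpha\in\Phi^+\cap w\Phi^-}\wh\alpha/\alpha)\,w=\pm c(O,wO)\,w$ and
shorter terms. These elements form an $R$-basis by Proposition 1.5.
\end{proof}

\begin{lem}
Let $M$ be a finite dimensional $\CZ$-module with $\hbar=1$, and let $X$ be a region. For all
$x$ in a dense subset of $X$, the following holds: $e_XM\ne0$ if and only if the orbit $Wx$
meets $\re\mu-C$ for some weight $\mu$ of $e_OM$.
\end{lem}

\begin{proof}
Suppose that a region $Y$ contains a point $y\in\re\mu-C$. If $\beta(\mu)=1$, then
$\beta(y)-1=\beta(y-\re\mu)$ is positive exactly when $\beta\in\Phi^-=U(O)$. So the wall
$\beta=1$ does not separate $Y$ and $O$. By Lemma 1.7 (ii),
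\begin{equation*}
\tag{3.3.1}
M(Y,\mu)\simeq M(O,\mu).
\end{equation*}
Together with Lemma 1.7 (i), this proves the ``if'' part for every $x\in X$.

Conversely, suppose that $M(X,\mu)\ne0$, and that $x-\re\mu$ lies on no mirror. Choose $w$ with
$w(x-\re\mu)\in-C$. Then $wx\in\re(w\mu)-C$, and
$M(O,w\mu)\simeq M(wX,w\mu)\ne0$ by (3.3.1).
\end{proof}

\begin{prop}
\begin{enumerate}
\item For each region $X$, there is a graded $W$-module $H_X$ of dimension $|W|$ such that
$e_O\CZ e_X\simeq\BH\otimes_{\BC W}H_X$.
\item $\CZ e_O\CZ=\CZ$. Hence $M\mapsto e_OM$ is an equivalence from $\CZ$-modules to
$\BH$-modules, and likewise for graded modules.
\end{enumerate}
\end{prop}

\begin{proof}
Put $P=e_O\CZ e_X$. By Proposition 1.5, it is a graded free $R$-module of rank $|W|$. Let
$R_+$ be the ideal of elements of positive degree. By the relations in 3.1, the subspace
$R_+P$ is stable under the $T_w$. Let $H_X$ be a graded complement which is stable under the
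$T_w$. A basis of $H_X$ is an $R$-basis of $P$, and (i) follows.

Consider the multiplication map
\begin{equation*}
m:\CZ e_O\otimes_{\BH}e_O\CZ\to\CZ .
\end{equation*}
The target is free over the polynomial ring $R^W$. By (i), the source is a direct summand of
a finite sum of copies of $\CZ e_O$, so it is also free over $R^W$. The kernel and the
cokernel of $m$ are killed by $e_O$, and so they are modules over $\CZ/\CZ e_O\CZ$.

We bound the support of this algebra in $\operatorname{Spec}R^W$. Let $M$ be a simple
$\CZ$-module over $(\lambda,\kappa)$. If $\kappa\ne0$, the grading allows us to rescale to
$\kappa=1$, and then $e_OM\ne0$ by Lemma 3.3. If $\kappa=0$ and $\alpha(\lambda)\ne0$ for all
$\alpha\in\Phi$, then $e_OM\ne0$ by Lemma 1.7 (ii). So the support lies in the locus
$\hbar=\prod_{\alpha\in\Phi}\alpha=0$, which has codimension at least 2.

Thus $m$ is a map of free modules which is an isomorphism outside codimension 2. Its
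determinant is therefore a unit, and (ii) follows.
\end{proof}

We use this equivalence to identify $\BH$-modules with $\CZ$-modules. In particular,
simple $\HH$-modules and simple $A$-modules have labels.

\begin{prop}
Let $M$ be a simple $\HH$-module with label $(\nu,E)$. Then $M$ is tempered if and only if
$\xi(E)$ is purely imaginary. It is tempered with real central character if and only if
$\xi(E)=0$, and in that case its central character is $\nu$.
\end{prop}

\begin{proof}
Let $\lambda$ be the central character of $M$. By Lemma 3.3,
\begin{equation*}
\|M\|=\min_{\mu}\ \dist(0,\re\mu-\ol C),
\end{equation*}
where $\mu\in W\lambda$ runs over the weights of the $\HH$-module $M$. The distance on the right
is at most $|\re\mu|=|\re\lambda|$. Equality holds exactly when $(\re\mu,x)\le0$ for all
$x\in C$. Hence

\medskip\noindent
(3.5.1) \ $M$ is tempered if and only if $\|M\|=|\re\lambda|$.

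\medskip
If $\xi(E)$ is purely imaginary, then $|\re\lambda|=|\nu|=\|M\|$ by Corollary 2.7, and $M$ is
tempered. Conversely, let $M$ be tempered, and choose $\lambda$ in its orbit so that
$\nu'=\re\lambda$ is dominant. By Lemma 2.3 (i), $\lambda$ is a weight of $e_{\nu'}M$. Since
$|\nu'|=\|M\|$, the uniqueness in 2.6 gives $\nu'=\nu$. So $\lambda$ is a weight of $E$, and
$\xi(E)=\lambda-\nu$ is purely imaginary. The last assertion follows, because the central
character is $\nu+\xi(E)$.
\end{proof}

\section{Springer correspondence}

\para{4.1.}
The simple $A$-modules with central character $0$ are the $\chi\in\Irr W$, with $V^*$ acting
by zero. Up to shift, they are also the simple graded $\BH$-modules. Let $L_{\chi}$ be the
corresponding graded $\CZ$-module, and let
\begin{equation*}
(\nu_{\chi},E_{\chi})
\end{equation*}
be its label. By Corollary 2.7 with $\kappa=0$, the map $\chi\mapsto(\nu_{\chi},E_{\chi})$ is a
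bijection from $\Irr W$ onto the set of labels $(\nu,E)$ with $\xi(E)=0$. Each $E_{\chi}$ is
graded. Up to shift, the $E_{\chi}$ with $\nu_{\chi}=\nu$ are all the simple graded
$Q_{\nu}$-modules, since such a module is killed by the central elements of positive degree.

Every $\chi\in\Irr W$ is realizable over $\BR$. So we can choose a primitive idempotent
$\e_{\chi}\in\BR W$ of type $\chi$ which is fixed by the anti-involution $w\mapsto w\iv$. We regard it
as an element of $\BH\subset\CZ$ through $w\mapsto T_w$. Put
$\e_{\nu}=\sum_{\nu_{\chi}=\nu}\e_{\chi}$. Let $J_t$ (resp. $J_t^+$) be the two-sided ideal of
$\BH$ generated by the $\e_{\chi}$ with $|\nu_{\chi}|<t$ (resp. $|\nu_{\chi}|\le t$).

\begin{prop}
Fix $t\ge0$ and put $\ol\BH=\BH/J_t$. Let $\nu,\nu'$ denote dominant points of norm $t$.
\begin{enumerate}
\item $J_t=e_O\CJ_te_O$ and $J_t^+=e_O\CJ_t^+e_O$. In particular, $\ol\BH$ and $J_t^+/J_t$ are
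torsion free over $\BC[\hbar]$.
\item $\e_{\nu}\ol\BH\e_{\nu'}=0$ if $\nu\ne\nu'$, and
$\e_{\nu}\ol\BH\e_{\nu}=B_{\nu}\otimes\BC[\hbar]$ for a graded subalgebra $B_{\nu}$ which contains
the $\e_{\chi}$ with $\nu_{\chi}=\nu$. There is a graded Morita equivalence between $Q_{\nu}$ and
$B_{\nu}$ which sends $e_{\nu}M$ to $\e_{\nu}M$ for every $\ol\BH$-module $M$.
\item $\ol\BH\e_{\nu}$ and $\e_{\nu}\ol\BH$ are finitely generated and projective over
$B_{\nu}[\hbar]$, and multiplication gives an isomorphism
\begin{equation*}
\bigoplus_{\nu}\ol\BH\e_{\nu}\otimes_{B_{\nu}[\hbar]}\e_{\nu}\ol\BH\ \simeq\ J_t^+/J_t.
\end{equation*}
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition 3.4, $\CZ\e_{\chi}$ is the graded projective cover of $L_{\chi}$. So $\CZ e_X$
is a direct sum of shifts of the modules $\CZ\e_{\chi}$, and $\CZ\e_{\chi}$ occurs exactly when
$e_XL_{\chi}\ne0$. Since $|\nu_{\chi}|=\|L_{\chi}\|$, the ideal $\CJ_t$ is generated by the
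$\e_{\chi}$ with $|\nu_{\chi}|<t$, and similarly for $\CJ_t^+$. With Theorem 2.5 (iv), this
gives (i).

Choose orthogonal idempotents $f_{\chi}\in Q_{\nu}$ of degree $0$, for $\nu_{\chi}=\nu$, such that
$Q_{\nu}f_{\chi}$ is the graded projective cover of a shift of $E_{\chi}$. This is possible
because the grading of $Q_{\nu}$ is bounded below, with finite dimensional components. Their
sum $f$ kills no simple graded $Q_{\nu}$-module, so $Q_{\nu}fQ_{\nu}=Q_{\nu}$. Hence Theorem 2.5
remains true with $e_{\nu}$ and $\CQ_{\nu}$ replaced by $f$ and $(fQ_{\nu}f)[\hbar]$.

We regard $f_{\chi}$ as an element of $\ol\CZ=\CZ/\CJ_t$. If $L_{\psi}$ is a $\ol\CZ$-module, then
$f_{\chi}L_{\psi}$ has dimension 1 for $\psi=\chi$, and is zero otherwise. So
$\ol\CZ f_{\chi}$ and $\ol\CZ\e_{\chi}$ are isomorphic up to shift. Thus there are homogeneous
elements $a_{\chi}\in f_{\chi}\ol\CZ\e_{\chi}$ and $b_{\chi}\in\e_{\chi}\ol\CZ f_{\chi}$ with
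$a_{\chi}b_{\chi}=f_{\chi}$ and $b_{\chi}a_{\chi}=\e_{\chi}$. Put $a=\sum a_{\chi}$,
$b=\sum b_{\chi}$ and $B_{\nu}=bQ_{\nu}a$. Transporting the statements of Theorem 2.5 by $a$ and
$b$, and multiplying by $e_O$ on both sides, we obtain (ii) and (iii).
\end{proof}

Let $M$ be a simple module over $\HH$ or over $A$. A \emph{lowest $W$-type} of $M$ is a
constituent $\chi$ of $M|_W$ for which $|\nu_{\chi}|$ is minimal. For $\HH$, restriction to $W$
is taken through $w\mapsto T_w$.

\begin{thm}
There is a canonical bijection $M\mapsto M_0$ from $\Irr\HH$ onto $\Irr(S\rtimes W)$ with the
following properties.
\begin{enumerate}
\item $M$ and $M_0$ have the same lowest $W$-types, with the same multiplicities. The point
$\nu=\nu_{\chi}$ is the same for all the lowest $W$-types $\chi$.
\item There is $\xi\in V_{\BC}$ such that $M_0$ has central character $\xi$ and $M$ has central
character $\nu+\xi$.
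\item $M$ is tempered if and only if $\xi$ is purely imaginary.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary 2.7 for $\kappa=1$ and $\kappa=0$, both sets are in bijection with the set of
labels. We match modules with the same label $(\nu,E)$. Then (ii) is part of Corollary 2.7, and
(iii) is Proposition 3.5.

Both $M$ and $M_0$ are killed by $J_{|\nu|}$. So they contain no $\chi$ with
$|\nu_{\chi}|<|\nu|$. By 2.6 and Proposition 4.2 (ii), they contain no $\chi$ with
$|\nu_{\chi}|=|\nu|$ and $\nu_{\chi}\ne\nu$. Moreover $\e_{\nu}M$ and $\e_{\nu}M_0$ are both
isomorphic to the nonzero $B_{\nu}$-module corresponding to $E$. The multiplicity of $\chi$ is
the rank of $\e_{\chi}$, and so (i) follows.
\end{proof}

\begin{thm}[Springer correspondence]
Let $W$ be a finite Coxeter group, and $\HH$ a graded Hecke algebra of $W$ with positive
parameters. There is a unique bijection $\chi\mapsto\pi_{\chi}$ from $\Irr W$ onto the set of
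irreducible tempered $\HH$-modules with real central character such that $\chi$ occurs in
$\pi_{\chi}|_W$. The central character of $\pi_{\chi}$ is $\nu_{\chi}$. The multiplicity of $\chi$
in $\pi_{\chi}$ is one, and every other constituent $\psi$ of $\pi_{\chi}|_W$ satisfies
$|\nu_{\psi}|>|\nu_{\chi}|$.
\end{thm}

\begin{proof}
Let $\pi_{\chi}$ be the simple $\HH$-module with label $(\nu_{\chi},E_{\chi})$, so that
$(\pi_{\chi})_0=\chi$. By 4.1 and Proposition 3.5, these are exactly the irreducible tempered
modules with real central character, and $\pi_{\chi}$ has central character $\nu_{\chi}$. By
Theorem 4.3 (i), $\chi$ is the only lowest $W$-type of $\pi_{\chi}$, and it has multiplicity one.

For uniqueness, let $\tau$ be a permutation of $\Irr W$ such that $\chi$ occurs in
$\pi_{\tau(\chi)}$ for all $\chi$. Then $|\nu_{\chi}|\ge|\nu_{\tau(\chi)}|$, with equality only if
$\tau(\chi)=\chi$. Summing over $\chi$ shows that $\tau$ is the identity.
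\end{proof}

\para{4.5.}
The correspondence can be computed from $W$ by finite linear algebra. By Proposition 3.4, we
have $e_XL_{\chi}\simeq\Hom_W(H_X,\chi)$, and Proposition 1.5 describes $H_X$ explicitly. Among
the regions $X$ such that $\chi$ occurs in $H_X$, choose one with $\|X\|$ minimal. By 2.6, the
point of $\ol X$ nearest to $0$ is $W$-conjugate to $\nu_{\chi}$.

Suppose that $\Phi$ is the root system of a reductive group. By [KL] and [L3], the irreducible
tempered modules with real central character restrict to $W$ as
$\sgn\otimes H^{\bullet}(\CB_e)_{\rho}$. The central character is half the neutral element of an
$\mathfrak{sl}_2$-triple through $e$. By (1) and the uniqueness in Theorem 4.4, our bijection is
then the classical Springer correspondence, tensored with $\sgn$.

\para{4.6.}
As an example, let $W$ be dihedral of order $2m$ with $m\ge3$ odd. The walls are $2m$ tangent
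lines of a circle about the origin. We have $Q_0\ne0$, since $\CI_0=0$. At a point of tangency,
$W_{\nu}$ is trivial and $Q_{\nu}$ is a polynomial ring in one variable. Now take the
intersection point of two walls whose roots make the angle $2j\pi/m$, where
$1\le j\le(m-1)/2$. Again $W_{\nu}$ is trivial. Only the outer one of the four adjacent regions
survives in $Q_{\nu}$, and $Q_{\nu}=\BC$. We have found $(m+3)/2=|\Irr W|$ orbits of points with
$Q_{\nu}\ne0$. By 4.1 there are no others, and the $\nu_{\chi}$ are pairwise distinct.

\section{Green functions}

\para{5.1.}
Fix $\chi\in\Irr W$. Put $\nu=\nu_{\chi}$, $t=|\nu|$, $\ol\BH=\BH/J_t$ and
$\ol A=\ol\BH/(\hbar)$. By Proposition 4.2 we have $B_{\nu}\simeq\e_{\nu}\ol A\e_{\nu}$. So
$B_{\nu}$ is nonnegatively graded, and its component of degree $0$ is spanned by the $\e_{\psi}$
with $\nu_{\psi}=\nu$. Let $\BC_{\chi}$ be the one dimensional $B_{\nu}$-module in degree $0$ on
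which $\e_{\chi}$ acts by 1. We define
\begin{equation*}
\BK_{\chi}=\ol\BH\e_{\nu}\otimes_{B_{\nu}[\hbar]}\BC_{\chi}[\hbar],\qquad
K_{\chi}=\BK_{\chi}/\hbar\BK_{\chi}=\ol A\e_{\nu}\otimes_{B_{\nu}}\BC_{\chi}.
\end{equation*}
By Proposition 4.2 (iii), $\BK_{\chi}$ is a free $\BC[\hbar]$-module of finite rank. It is a graded
quotient of $\BH\e_{\chi}=R\otimes\chi$.

\begin{prop}
\begin{enumerate}
\item $\BK_{\chi}/(\hbar-1)\BK_{\chi}\simeq\pi_{\chi}$. Hence $K_{\chi}$ is the graded module
associated to the filtration of $\pi_{\chi}$ by the subspaces $S_{\le j}\cdot\chi$.
\item $K_{\chi}$ is the largest graded quotient of the $A$-module $S\otimes\chi$ in which every
$W$-type $\psi$ of positive degree satisfies $|\nu_{\psi}|>|\nu_{\chi}|$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $M=\BK_{\chi}/(\hbar-1)\BK_{\chi}$. It is generated by $\e_{\nu}M=\BC_{\chi}$. Since
$\e_{\nu}\pi_{\chi}\simeq\BC_{\chi}$, it maps onto $\pi_{\chi}$, and $S^W$ acts on $M$ by the central
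character $\nu$ of $\pi_{\chi}$. By Lemma 2.3 (i), no composition factor of $M$ is killed by
$e_{\nu}$. By Proposition 4.2 (ii), none is killed by $\e_{\nu}$. As $\dim\e_{\nu}M=1$, the module
$M$ is simple. Finally, $\BK_{\chi}$ is torsion free and is generated by $\chi$ in degree $0$, so
it is the Rees module of the stated filtration. This proves (i).

By definition, $K_{\chi}$ is the quotient of $\ol A\e_{\chi}$ by the submodule generated by the
part of $\e_{\nu}\ol A\e_{\chi}$ of positive degree. Also $\e_{\nu'}\ol A\e_{\chi}=0$ for every
dominant $\nu'\ne\nu$ of norm $t$. This gives (ii).
\end{proof}

Let $\iota$ be the anti-involution of $A$ which fixes $S$ and sends $w$ to $w\iv$. It fixes every
$\e_{\chi}$. By means of $\iota$, the dual $K_{\psi}^*$ is a left $A$-module, with the same
$W$-types as $K_{\psi}$.

\begin{thm}
Let $\chi,\psi\in\Irr W$ and $i\ge0$.
\begin{enumerate}
\item If $\nu_{\psi}\ne\nu_{\chi}$ and $|\nu_{\psi}|\ge|\nu_{\chi}|$, then
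$\Ext^i_A(K_{\chi},K_{\psi})=0$.
\item If $\nu_{\psi}\ne\nu_{\chi}$, then $\Ext^i_A(K_{\chi},K_{\psi}^*)=0$.
\item If $\nu_{\psi}=\nu_{\chi}$, then
$\Ext^i_A(K_{\chi},K_{\psi})\simeq\Ext^i_{\HH}(\pi_{\chi},\pi_{\psi})$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\kappa\in\{0,1\}$, and specialize $\hbar$ to $\kappa$. Let $F'$ and $F''$ be the
specializations of $\BH/J_t$ and $\BH/J_t^+$, for any $t$. By Proposition 4.2 (i), the kernel $I$
of $F'\to F''$ is the specialization of $J_t^+/J_t$. By Proposition 4.2 (iii), $I$ is a
projective left $F'$-module, and $\Hom_{F'}(I,M)=0$ for every $F''$-module $M$. The resolution
$0\to I\to F'\to F''\to0$ gives $\Ext^j_{F'}(F'',M)=0$ for $j>0$. So Ext groups between
$F''$-modules can be computed over $F'$. By induction along the chain of ideals, Ext groups
between $F'$-modules can be computed over $F=\BH/(\hbar-\kappa)$.

Now let $t=|\nu_{\chi}|$ and $\nu=\nu_{\chi}$. The module $F'\e_{\nu}$ is projective over
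$B_{\nu}$. So a projective resolution of $\BC_{\chi}$ over $B_{\nu}$ induces a projective
resolution of $F'\e_{\nu}\otimes_{B_{\nu}}\BC_{\chi}$ over $F'$. Hence, for every $F'$-module $M$,
\begin{equation*}
\tag{5.3.1}
\Ext^i_F(F'\e_{\nu}\otimes_{B_{\nu}}\BC_{\chi},M)\simeq\Ext^i_{B_{\nu}}(\BC_{\chi},\e_{\nu}M).
\end{equation*}
The first argument on the left is $K_{\chi}$ for $\kappa=0$, and $\pi_{\chi}$ for $\kappa=1$.

Under the hypothesis of (i), both $K_{\psi}$ and $K_{\psi}^*$ are $F'$-modules killed by
$\e_{\nu}$, by Proposition 5.2 (ii). This gives (i), and also (ii) when
$|\nu_{\psi}|\ge|\nu_{\chi}|$. The remaining case of (ii) follows from
$\Ext^i_A(K_{\chi},K_{\psi}^*)\simeq\Ext^i_A(K_{\psi},K_{\chi}^*)$. In (iii), both sides are
isomorphic to $\Ext^i_{B_{\nu}}(\BC_{\chi},\BC_{\psi})$ by (5.3.1).
\end{proof}

\para{5.4.}
Order the points $\nu_{\chi}$ by their norms, breaking ties arbitrarily. This orders the
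blocks $\{\chi\mid\nu_{\chi}=\nu\}$ of $\Irr W$. Proposition 5.2 (ii) and Theorem 5.3 (ii) say that
the $K_{\chi}$ form a Kostka system for this ordered partition, in the sense of [K2].

Let $d_1,\dots,d_n$ be the degrees of $W$ on $V$, and let $\ol S=\bigoplus_j\ol S_j$ be the
coinvariant algebra. We define matrices $\Omega$ and $K$, indexed by $\Irr W$, by
\begin{equation*}
\Omega_{\chi\psi}(q)=\sum_j[\ol S_j\otimes\chi:\psi]\,q^j,\qquad
K_{\chi\psi}(q)=\sum_j[(K_{\chi})_j:\psi]\,q^j.
\end{equation*}
The Lusztig--Shoji algorithm ([L2], [Sh1]; we use the normalization of [K2]) solves the equation
$\Omega={}^tP\Lambda P$ over $\mathbf Q(q)$. Here $\Lambda$ is block diagonal, and $P$ is block upper
triangular with identity diagonal blocks. Since $\Omega\equiv1\bmod q$, there is exactly one
solution.

\begin{thm}
The solution of the Lusztig--Shoji algorithm for the ordered partition in 5.4 is $P=K$, and
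$\Lambda$ has entries in $\BZ[q]$. In particular, the entries of $P$ are polynomials with
nonnegative integer coefficients. They do not depend on the way in which ties are broken, and
$P_{\chi\psi}(1)$ is the multiplicity of $\psi$ in $\pi_{\chi}$.
\end{thm}

\begin{proof}
The matrix $K$ has the required shape by Proposition 5.2 (ii), and $K_{\chi\psi}(1)$ is the stated
multiplicity by Proposition 5.2 (i). We write $\dim_q$ for the graded dimension, and put
$p(q)=\prod_i(1-q^{d_i})$. Define
\begin{equation*}
\Lambda_{\eta\eta'}=p(q)\,\dim_q(\e_{\eta}B_{\nu}\e_{\eta'})\qquad
\text{if }\nu_{\eta}=\nu_{\eta'}=\nu,
\end{equation*}
and $\Lambda_{\eta\eta'}=0$ if $\nu_{\eta}\ne\nu_{\eta'}$. These entries lie in $\BZ[q]$, because
$B_{\nu}$ is a finitely generated, nonnegatively graded $S^W$-module.

Fix $\nu$, and let $\ol A$ be as in 5.1 with $t=|\nu|$. The right $B_{\nu}$-module
$\e_{\psi}\ol A\e_{\nu}$ is graded and projective, so it is a direct sum of shifts of the modules
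$\e_{\eta}B_{\nu}$ with $\nu_{\eta}=\nu$. Tensoring with $\BC_{\eta}$ shows that the graded
multiplicity of $\e_{\eta}B_{\nu}$ is $\dim_q\e_{\psi}K_{\eta}=K_{\eta\psi}(q)$. Applying $\iota$, we
find that $B_{\nu}\e_{\eta'}$ has graded multiplicity $K_{\eta'\chi}(q)$ in
$\e_{\nu}\ol A\e_{\chi}$.

By Proposition 4.2 (i) and (iii), $A$ has a filtration by two-sided ideals whose quotients are
direct sums of the bimodules $\ol A\e_{\nu}\otimes_{B_{\nu}}\e_{\nu}\ol A$, with each $\nu$ occurring
once. Therefore
\begin{equation*}
\Omega_{\psi\chi}=p(q)\,\dim_q(\e_{\psi}A\e_{\chi})
   =\sum_{\eta,\eta'}K_{\eta\psi}\,\Lambda_{\eta\eta'}\,K_{\eta'\chi},
\end{equation*}
where we have used the symmetry of $\Omega$. Thus $\Omega={}^tK\Lambda K$, and the theorem follows
from the uniqueness of the solution.
\end{proof}

\end{document}
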